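\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{procedure}[theorem]{Procedure}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ee}{\mathrm e}
\newcommand{\cs}{c^*_{k,\ell}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title[Hitting times for perfect matchings in dense hypergraphs]{Hitting Times and the Decision Problem for Perfect Matchings in Random Sparsifications of Dense Hypergraphs}
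\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H$ be an $n$-vertex $k$-uniform hypergraph whose minimum $\ell$-degree exceeds the threshold for perfect fractional matchings by $\Omega(n^{k-\ell})$, and let $H_p$ retain each edge of $H$ independently with probability $p$. Han and Zhao gave a polynomial-time algorithm which, knowing $H$, decides with high probability whether $H_p$ has a perfect matching, provided that $p\ge C\log n/n^{k-1}$.

We remove both the restriction on $p$ and the need to know $H$. Our algorithm reads only $H_p$, and with high probability it is correct for all $p\in[0,1]$ simultaneously. It rests on a hitting time theorem: when the edges of $H$ are added in random order, a perfect matching appears as soon as no vertex is isolated and one divisibility condition is met. For Dirac hypergraphs, including those at the exact codegree threshold, the divisibility condition can be omitted. This extends Kahn's hitting time theorem for Shamir's problem from complete hypergraphs to Dirac hypergraphs, where the threshold was known only up to a constant factor.

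The proof does not use Kahn's theorem. Its main new ingredient is a density increment argument which turns a large family of possible leftover sets into a spread family, using the random edges at each vertex at most once.
\end{abstract}

\maketitle

\section{Introduction}

Many questions about designs, transversals and tilings ask for a partition of a ground set into permitted blocks, that is, for a perfect matching in a hypergraph. A \emph{$k$-graph} is a hypergraph whose edges all have size $k$. A \emph{matching} is a family of pairwise disjoint edges, and it is \emph{perfect} if no vertex is left uncovered. For $k=2$ the existence of a perfect matching can be decided in polynomial time \cite{Edmonds}, whereas for $k\ge3$ the problem is $\mathsf{NP}$-complete \cite{Karp}. We assume $k\ge3$ throughout.

Two classes of inputs are nevertheless well understood. In dense $k$-graphs the obstructions come from divisibility, and they can be detected efficiently. In random $k$-graphs the obstruction is an isolated vertex. A random subgraph of a dense $k$-graph can suffer from either kind. In this paper we show that, at every density, it typically suffers from no other, and that both kinds can be detected from the subgraph alone.

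\subsection{Perfect matchings in dense hypergraphs}

For $1\le\ell\le k-1$, the minimum $\ell$-degree $\delta_\ell(H)$ of a $k$-graph $H$ is the least number of edges containing a set of $\ell$ vertices. A \emph{perfect fractional matching} is a nonnegative weighting of the edges with total weight $1$ at every vertex. Let $\cs$ be the infimum of all $c$ such that $\delta_\ell(H)\ge c\binom{n-\ell}{k-\ell}$ forces a perfect fractional matching in every sufficiently large $n$-vertex $k$-graph. One has $\cs\ge1-(1-1/k)^{k-\ell}\ge1/k$. The first inequality was conjectured to be an equality in \cite{AFHRRS}, and this follows from the recent proof of Feige's conjecture (see \cite{MS}). Our proofs do not need the exact value. We call an $n$-vertex $k$-graph $H$ \emph{$(\ell,\gamma)$-dense} if
\[
k\mid n\qquad\text{and}\qquad\delta_\ell(H)\ge(\cs+\gamma)\binom{n-\ell}{k-\ell}.
\]

Such a $k$-graph need not have a perfect matching. Following work of Keevash, Knox and Mycroft \cite{KKM}, Han \cite{Han} and Han and Treglown \cite{HT}, Gan and Han \cite{GH} showed how to decide in polynomial time whether it does. Han and Zhao \cite{HZ} extended this to the random subgraph $H_p$, in which each edge of $H$ is kept independently with probability $p$. We write \emph{a.a.s.}\ to mean with probability tending to $1$ as $n\to\infty$, uniformly over the choice of $H$.

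\begin{theorem}[Han and Zhao {\cite[Theorem 1.4]{HZ}}]\label{thm:HZ}
For $1\le\ell\le k-1$ and $\gamma>0$ there are $c=c(k)$, $C>0$ and an algorithm with running time $O(n^c)$ with the following property. Suppose that it is given an $(\ell,\gamma)$-dense $n$-vertex $k$-graph $H$ and access to $H_p$, where $p\ge C\log n/n^{k-1}$. If it rejects, then $H_p$ has no perfect matching, and if it accepts, then a.a.s.\ $H_p$ has one.
\end{theorem}

The constant $C$ is large, so this theorem does not cover the range in which the isolated vertices disappear. The algorithm also needs the host $H$, from which it computes a partition and a lattice. Our main result has neither limitation. We couple the $k$-graphs $H_p$ in the usual way: the edges $e\in H$ receive independent uniform values $\xi_e\in[0,1]$, and $H_p=\{e:\xi_e\le p\}$. As $p$ grows, the edges of $H$ thus appear one at a time in uniformly random order.

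\begin{theorem}[Main result]\label{thm:main}
For every $k\ge3$ there are $c=c(k)$ and a deterministic algorithm with running time $O(n^c)$, whose only input is an $n$-vertex $k$-graph, with the following properties.
\begin{itemize}
\item It accepts every $k$-graph that has a perfect matching.
\item Fix $1\le\ell\le k-1$ and $\gamma>0$, and let $H$ be an $(\ell,\gamma)$-dense $n$-vertex $k$-graph. Then a.a.s., for all $p\in[0,1]$ simultaneously, the algorithm accepts $H_p$ if and only if $H_p$ has a perfect matching.
\end{itemize}
\end{theorem}

The degree condition is asymptotically optimal unless $\mathsf P=\mathsf{NP}$. Indeed, the theorem includes the case $p=1$, and Szyma\'nska \cite{Szy} proved that the decision problem is $\mathsf{NP}$-complete for every relative $\ell$-degree below $1-(1-1/k)^{k-\ell}$.

\subsection{Labellings and the hitting time}

To prove Theorem~\ref{thm:main} we identify the very edge that creates the first perfect matching. We describe divisibility obstructions by labelling the vertices with elements of a group. This is a compact form of the lattices and coset groups used in \cite{KKM,Han,GH}.

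\begin{definition}
A \emph{labelling} of a $k$-graph with vertex set $V$ is a map $\phi:V\to\Gamma$, where $\Gamma$ is a finite abelian group. The \emph{residue} of $S\subseteq V$ is $\phi(S):=\sum_{v\in S}\phi(v)$, and $S$ is \emph{balanced} if $\phi(S)=0$. For a matching $M$ put $\phi(M):=\phi(V(M))$. We call $M$ a \emph{solution} if $\phi(M)=\phi(V)$.
\end{definition}

A perfect matching is a solution for every labelling. Every solution contains a solution with fewer than $|\Gamma|$ edges (Fact~\ref{fact:zero}), so having a solution is a matter of containing a subgraph of bounded size.

\begin{theorem}[Hitting time]\label{thm:hit}
Fix $k\ge3$, $1\le\ell\le k-1$ and $\gamma>0$. Every $(\ell,\gamma)$-dense $k$-graph $H$ has a labelling $\phi:V(H)\to\Gamma$ with $|\Gamma|\le k^k$ such that a.a.s.\ the following holds for all $p\in[0,1]$ simultaneously: $H_p$ has a perfect matching if and only if it has no isolated vertex and contains a solution.
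\end{theorem}

When the minimum degree itself forces a perfect matching, a solution appears early. Alon, Frankl, Huang, R\"odl, Ruci\'nski and Sudakov \cite{AFHRRS} showed that the asymptotic threshold for forcing a perfect matching is $\max\{1/2,\cs\}$. For $k\mid n$, let $m_{k-1}(k,n)$ be the least minimum codegree that forces a perfect matching on $n$ vertices. R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS} determined it for large $n$; it equals $n/2-O(1)$.

\begin{corollary}\label{cor:dirac}
Fix $k\ge3$, $1\le\ell\le k-1$ and $\gamma>0$. Let $H$ be an $n$-vertex $k$-graph with $k\mid n$ such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\delta_\ell(H)\ge(\max\{1/2,\cs\}+\gamma)\binom{n-\ell}{k-\ell}$, or
\item $\delta_{k-1}(H)\ge m_{k-1}(k,n)$.
\end{enumerate}
Then a.a.s.\ the process $(H_p)$ acquires a perfect matching at the moment it loses its last isolated vertex. Consequently, for every $p=p(n)$,
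\[
\PP[H_p\text{ has a perfect matching}]=\exp\Big(-\sum_{v\in V(H)}(1-p)^{\deg_H(v)}\Big)+o(1).
\]
\end{corollary}

\subsection{Good labellings and the main technical result}

From now on $q:=k^k$. An \emph{absorber} for a set $B\subseteq V(H)$ is a set $A\subseteq V(H)\setminus B$ such that both $H[A]$ and $H[A\cup B]$ have perfect matchings.

\begin{definition}\label{def:good}
Let $\alpha>0$ and let $a$ be a positive multiple of $k$. A labelling $\phi:V\to\Gamma$ of an $n$-vertex $k$-graph $H$ is \emph{$(\alpha,a)$-good} if $|\Gamma|\le q$ and the following hold.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} Some homomorphism $\pi:\Gamma\to\ZZ/k\ZZ$ satisfies $\pi(\phi(v))=1$ for all $v\in V$.
\item\label{L2} Every vertex lies in at least $\alpha n^{k-1}$ balanced edges.
\item\label{L3} $\Gamma$ is generated by the \emph{frequent} labels, meaning those carried by at least $\alpha n$ vertices.
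\item\label{L4} Every nonempty balanced set of size at most $q$ has at least $\alpha\binom na$ absorbers of size $a$.
\end{enumerate}
\end{definition}

\begin{lemma}[Labelling lemma]\label{lem:label}
For all $k\ge3$, $1\le\ell\le k-1$ and $\gamma>0$ there are $\alpha$ and $a$ such that every sufficiently large $(\ell,\gamma)$-dense $k$-graph has an $(\alpha,a)$-good labelling.
\end{lemma}

Our main technical result says that an arbitrarily small multiple of the density $\log n/n^{k-1}$ is enough for a perfect matching, as long as every vertex is guaranteed some random edges of its own.

\begin{theorem}[Main technical result]\label{thm:tech}
Fix $k\ge3$, $1\le\ell\le k-1$, $a\in k\mathbb N$ and $\gamma,\alpha,\varepsilon,\kappa>0$, and let $n$ be sufficiently large. Let $H$ be an $(\ell,\gamma)$-dense $n$-vertex $k$-graph with an $(\alpha,a)$-good labelling. Suppose that
\begin{enumerate}[label=\textup{(\roman*)}]
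\item $X\subseteq V(H)$ is balanced and $|X|\ge n-n/\log n$;
\item for each $v\in X$, $E_v$ is a set of at least $\varepsilon n^{k-1}$ balanced edges containing $v$.
\end{enumerate}
Let $G$ consist of $H_p$, where $p=\varepsilon\log n/n^{k-1}$, together with a list of $\lceil\varepsilon\log n\rceil$ uniformly random members of $E_v$ for each $v\in X$, all choices being independent. Then $G[X]$ has a perfect matching with probability at least $1-n^{-\kappa}$.
\end{theorem}

\subsection{Related works}

For the complete host, the threshold for a perfect matching is the subject of Shamir's problem. Johansson, Kahn and Vu \cite{JKV} found its order, and Kahn \cite{Kahn1,Kahn2} obtained the sharp threshold and the hitting time by an entropy argument. Le\'on and Liu \cite{LL} recently adapted that argument to loose Hamilton cycles, again in the complete host. Our proof is different, and in particular gives a short proof of Kahn's hitting time theorem.

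For Dirac hypergraphs, the order of the threshold was found by Pham, Sah, Sawhney and Simkin \cite{PSSS} in case (a) of Corollary~\ref{cor:dirac}, and independently by Kang, Kelly, K\"uhn, Osthus and Pfenninger \cite{KKKOP} in both cases; see also \cite{KMP}. These papers, like \cite{HZ}, apply the theorem of Frankston, Kahn, Narayanan and Park \cite{FKNP}, which loses a constant factor. For Hamilton cycles in dense host \emph{graphs}, hitting time theorems were proved in \cite{Joh,AK,Wang}. We know of no earlier sharp threshold or hitting time theorem for perfect matchings in general dense hosts with $k\ge3$.

\section{Proof ideas}

\subsection{Proof outline for Theorem~\ref{thm:tech}}

A random subset $M$ of a finite set is \emph{$\sigma$-spread} if $\PP[S\subseteq M]\le\sigma^{|S|}$ for every set $S$. The spread method halves the number of missing edges in each round of sprinkling, so it needs about $\log n$ rounds to complete a perfect matching. We can afford only a small fraction of these.

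We first use $O(\log\log n)$ rounds to cover all but $u=n/(\log n)^{O(1)}$ vertices. We do not commit to one matching. Instead we keep a family $\cF$ of possible leftover sets, which contains an $\ee^{-o(u)}$ fraction of all $u$-sets. If a random member of $\cF$ were an $O(u/n)$-spread set of \emph{vertices}, then a suitable random perfect matching on it would be a roughly $u/n^k$-spread set of \emph{edges}. This is so much smaller than $n^{1-k}$ that $\log n$ further rounds would cost almost nothing.

However, $\cF$ is not spread: for example, a vertex that is still isolated lies in every member. If a set $S$ violates spreadness, we pass to the members containing $S$, which gains a factor $4^{|S|}$ in normalised density. We then match each $v\in S$ by an edge from its own list, and pass to the members containing that edge. Since $\cF$ is so dense, almost every edge at $v$ costs a factor of at most $2$, so a list of length $\varepsilon\log n$ is very unlikely to fail. The net gain forces the procedure to stop after $o(u)$ steps, and then the family is spread.

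Passing to the link of a set that violates spreadness is familiar from sunflowers \cite{ALWZ} and spread approximations \cite{KZ}. The new point is to alternate this step with the exposure of edges at the offending vertices.

\subsection{Proof outline for Theorems~\ref{thm:hit} and~\ref{thm:main}}

As in Kahn's reduction \cite{Kahn1}, we first cover the vertices that have too few edges. We use two levels of low degree, as in \cite{NST}. The covering edges may have any residues, but a.a.s.\ they use only residues shared by many edges of $H$. Their total can therefore be cancelled by a bounded matching. The failure probability in Theorem~\ref{thm:tech} allows a union bound over all bounded matchings, which replaces the partial exposure procedure of \cite{HZ}.

The algorithm does not know the labelling. It checks that every bounded set of vertices can be covered so that the perfect matching equations of the remaining $k$-graph have a solution in $\ZZ$. We show that this produces a solution for \emph{every} labelling with $|\Gamma|\le q$.

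Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:label} proves the labelling lemma, and Section~\ref{sec:cluster} builds spread matchings from it. The density increment is carried out in Section~\ref{sec:repair}. Theorems~\ref{thm:tech}, \ref{thm:hit} and~\ref{thm:main} are proved in Sections~\ref{sec:tech}, \ref{sec:hit} and~\ref{sec:alg}, and Corollary~\ref{cor:dirac} in Section~\ref{sec:dirac}.

\section{Preliminaries}\label{sec:prelim}

We identify a $k$-graph with its edge set. Logarithms are natural unless a base is shown, and constants in a hierarchy $x\ll y$ are chosen from right to left.

We quote two results on dense $k$-graphs. The second is a weak form of the partition lemma of Gan and Han, with $\delta=1/k$ and with all exceptional parts merged into $V_0$.

\begin{theorem}[Chang, Ge, Han and Wang \cite{CGHW}]\label{thm:almost}
Let $1/n\ll\gamma,1/k$. Every $n$-vertex $k$-graph $H$ with $\delta_\ell(H)\ge(\cs+\gamma)\binom{n-\ell}{k-\ell}$ has a matching that leaves at most $2k-\ell-1$ vertices uncovered.
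\end{theorem}

\begin{lemma}[{\cite[Lemma 2.2]{GH}}]\label{lem:partition}
Let $1/n\ll\beta\ll\eta\ll1/k$, and let $H$ be an $n$-vertex $k$-graph with $\delta_\ell(H)\ge\frac1k\binom{n-\ell}{k-\ell}$. Then $V(H)$ has a partition $V_0,V_1,\dots,V_d$ with $d\le k$ and $|V_0|\le\eta n$ such that for each $i\in[d]$ the following holds. We have $|V_i|\ge\beta n$, and for any distinct $x,y\in V_i$ there are at least $\beta n^{2^kk-1}$ sets $S$ of size $2^kk-1$ for which $H[S\cup\{x\}]$ and $H[S\cup\{y\}]$ both have perfect matchings.
\end{lemma}

Such a set $S$ is called a \emph{reachable set} for $x$ and $y$. The next fact follows by applying the pigeonhole principle to partial sums.

\begin{fact}\label{fact:zero}
In an abelian group of order at most $q$, every sequence of $q$ elements has a nonempty subsequence with sum zero. Hence every finite sequence has a subsequence with fewer than $q$ terms and the same sum. In particular, every element of the subgroup generated by a set $D$ is a sum of fewer than $q$ elements of $D$, with repetition allowed.
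\end{fact}

For a family $\cA$ of $i$-sets and a set $Y$, let $d_Y(\cA)$ be the fraction of the $i$-subsets of $Y$ that lie in $\cA$. Adding, deleting or exchanging one element of $Y$ changes $d_Y(\cA)$ by at most $i/|Y|$.

\begin{lemma}\label{lem:sample}
Let $1/j\ll c\ll\rho,1/s$, and let $Y$ be a uniformly random $j$-subset of a set $X$. Consider families of sets of a common size at most $s$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For any such family $\cA$ we have $\PP[|d_Y(\cA)-d_X(\cA)|>\rho]\le\ee^{-cj}$.
\item Suppose that at most $s$ such families are assigned to each set $R\subseteq X$ with $|R|\le s$. With probability at least $1-\ee^{-cj}$, we have $|d_Y(\cA)-d_X(\cA)|\le\rho$ for every family $\cA$ assigned to a subset of $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\EE d_Y(\cA)=d_X(\cA)$. McDiarmid's inequality for random subsets (see \cite[Lemma 6.1]{LW}) bounds the probability in (a) by $2\exp(-2\rho^2j/s^2)$.

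For (b), order $Y$ at random, fix at most $s$ positions, and condition on the set $R$ occupying them. Then $Y\setminus R$ is a uniformly random subset of $X\setminus R$, and removing $R$ changes all densities by $O(1/j)$. Apply the bound above with $\rho/2$, and sum over the $O(j^s)$ choices of positions and of a family.
\end{proof}

We also need a truncated form of the spread theorem of \cite{FKNP}. We include a proof, which is the minimal fragment argument of Park and Pham \cite{PP}. Here $E_p$ contains each element of $E$ independently with probability $p$.

\begin{lemma}\label{lem:fragment}
Let $M$ be a $\sigma$-spread random subset of a finite set $E$, with $|M|\le N$ always. Let $1\le h\le N$ and $400\sigma(1+\log_2(N/h))\le p\le1$. With probability at least $1-2\cdot10^{-h}$, some set in the support of $M$ has fewer than $h$ elements outside $E_p$.
\end{lemma}

\begin{proof}
Put $j=\lfloor\log_2(N/h)\rfloor+1$ and $N_i=N/2^i$, so that $N_j<h\le N_{j-1}$. Let $W_0,\dots,W_{j-1}$ be copies of $E_{400\sigma}$, independent of each other and of $M$. Their union can be coupled to lie in $E_p$. Let $\cM_0$ be the support of $M$, and set
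\[
\cM_{i+1}=\{S\setminus W_i:S\in\cM_i,\ |S\setminus W_i|\le N_{i+1}\}.
\]
It suffices to show that $\cM_j\ne\emptyset$ with the stated probability.

Fix $W_0,\dots,W_{i-1}$. For every $Z\subseteq E$ that contains a member of $\cM_i$, fix one such member $S(Z)$. Suppose that $M$ contains a member of $\cM_i$ but no member of $\cM_{i+1}$. Let $T$ be a smallest subset of $M$ of the form $S\setminus W_i$ with $S\in\cM_i$. Then $|T|>N_i/2$. For $Z=W_i\cup T$, the set $S(Z)$ is defined and $S(Z)\setminus W_i\subseteq T$. By minimality equality holds, so $T\subseteq S(Z)$. The probability of our supposition is therefore at most
\[
\sum_Z\sum_{\substack{T\subseteq S(Z)\\|T|>N_i/2}}\PP[W_i=Z\setminus T]\,\sigma^{|T|}\le\sum_Z\PP[W_i=Z]\,2^{N_i}400^{-N_i/2}\le10^{-N_i}.
\]
Since $M\in\cM_0$ and $\sum_{i<j}10^{-N_i}\le2\cdot10^{-h}$, the lemma follows.
\end{proof}

\section{The labelling lemma}\label{sec:label}

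We use the lattice-based absorbers of Han \cite{Han}. Unlike \cite{GH,HZ}, we do not classify the exceptional vertices. Each of them simply receives a label that makes many of its edges balanced.

\begin{proof}[Proof of Lemma~\ref{lem:label}]
Choose $1/n\ll\alpha\ll\mu\ll1/m\ll\beta\ll\eta\ll\gamma,1/k$ with $k\mid m$. Take the partition from Lemma~\ref{lem:partition}, and put $V'=V\setminus V_0$. The \emph{index vector} of $S\subseteq V'$ is $\mathbf i(S)=(|S\cap V_1|,\dots,|S\cap V_d|)$. Let $I$ consist of the vectors that are index vectors of at least $\mu n^k$ edges of $H[V']$, and call those edges \emph{robust}. At most $q\mu n^k$ edges of $H[V']$ are not robust. Let $L\subseteq\ZZ^d$ be generated by $I$, let $\Gamma=\ZZ^d/L$, and let $\mathbf u_1,\dots,\mathbf u_d$ be the unit vectors.

\medskip
\textbf{Step 1: The order of $\Gamma$.}
A random $m$-subset of $V'$ spans at most $q\mu(2m)^k<1/2$ non-robust edges in expectation. By Lemma~\ref{lem:sample}, there is therefore an $m$-set $Y\subseteq V'$ that spans only robust edges, contains at least $k$ vertices of each $V_i$ with $i\in[d]$, and satisfies $\delta_\ell(H[Y])\ge(\cs+\gamma/2)\binom{m-\ell}{k-\ell}$. Obtain $Y_i$ from $Y$ by deleting $k$ vertices of $V_i$. Both $H[Y]$ and $H[Y_i]$ have perfect fractional matchings, so $\mathbf i(Y)$ and $\mathbf i(Y_i)$ lie in the real span of $I$. So does their difference $k\mathbf u_i$. Thus $I$ contains $d$ linearly independent vectors. Each has Euclidean length at most $k$, and Hadamard's inequality gives $|\Gamma|\le k^d\le q$.

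\medskip
\textbf{Step 2: The labels.}
Define $\psi:V'\to\Gamma$ by $\psi(x)=\mathbf u_i+L$ for $x\in V_i$. Every vertex has degree at least $\frac1k\binom{n-1}{k-1}$. Hence there is $\alpha_0=\alpha_0(k)>0$ such that each $v\in V$ has a family $\cT_v$ of at least $\alpha_0n^{k-1}$ sets $T\in\binom{V'}{k-1}$, all with the same index vector, for which $T\cup\{v\}\in H$. Put $\phi(v)=-\psi(T)$ for $T\in\cT_v$. The coordinate sum modulo $k$ vanishes on $L$, and this gives \ref{L1}.

If $v\in V'$ and $\phi(v)\ne\psi(v)$, then none of the edges $T\cup\{v\}$ with $T\in\cT_v$ is robust. So there are at most $kq\mu n/\alpha_0\le\sqrt\mu\,n$ such vertices. For every $v\in V$, all but $\sqrt\mu\,n^{k-1}$ sets in $\cT_v$ avoid them, which gives \ref{L2}. Each generator $\mathbf u_i+L$ is the label of at least $\beta n/2$ vertices, which gives \ref{L3}.

\medskip
\textbf{Step 3: The absorbers.}
Let $B$ be balanced with $1\le|B|\le q$, and let $\mathbf w=\sum_{v\in B}\mathbf i(T_v)$, where $T_v\in\cT_v$. Since $\phi(B)=0$, we have $\mathbf w\in L$. Write
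\[
\mathbf w+\mathbf x_1+\dots+\mathbf x_r=\mathbf y_1+\dots+\mathbf y_s,\qquad\mathbf x_i,\mathbf y_j\in I.
\]
The number of possible triples $(d,I,\mathbf w)$ is bounded in terms of $k$, so we can take $r+s$ bounded in terms of $k$. We now choose sets that are disjoint from each other and from $B$.

First choose $T_v\in\cT_v$ for $v\in B$, edges $e_i$ of $H[V']$ with index vectors $\mathbf x_i$, and edges $f_j$ of $H[V']$ with index vectors $\mathbf y_j$. The sets $Q=\bigcup_vT_v\cup\bigcup_ie_i$ and $Q'=\bigcup_jf_j$ have the same index vector, so there is a bijection $x\mapsto x'$ from $Q$ to $Q'$ that preserves the parts. Next choose a reachable set $S_x$ for each pair $x,x'$. Then $A=Q\cup Q'\cup\bigcup_xS_x$ is an absorber for $B$. Indeed, $A$ is partitioned by the edges $f_j$ and the sets $S_x\cup\{x\}$, while $A\cup B$ is partitioned by the edges $T_v\cup\{v\}$, the edges $e_i$ and the sets $S_x\cup\{x'\}$. Finally, add disjoint edges to $A$ until its size is a fixed multiple $a=a(k)$ of $k$.

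Whenever we chose a set of size $t$ we had $\Omega(n^t)$ options, and each absorber arises in $O(1)$ ways. The implied constants depend only on $\mu$, $\beta$ and $k$, so \ref{L4} holds.
\end{proof}

\section{Random clustering lemma}\label{sec:cluster}

In this section $H$ is an $(\ell,\gamma)$-dense $k$-graph on $V$ with an $(\alpha,a)$-good labelling, and constants may depend on $k,\gamma,\alpha$ and $a$. We use three kinds of \emph{test families}, each assigned to a \emph{root}:
\begin{itemize}
\item for each $\ell$-set $S$, the $(k-\ell)$-sets $T$ with $S\cup T\in H$, with root $S$;
\item for each nonempty balanced set $B$ with $|B|\le q$, its absorbers of size $a$, with root $B$;
\item for each frequent label, the singletons carrying it, with root $\emptyset$.
\end{itemize}
A set $X\subseteq V$ is \emph{$\rho'$-typical} if $|d_X(\cA)-d_V(\cA)|\le\rho'$ for every test family $\cA$. Put $\rho=\min\{\alpha,\gamma\}/4$. A set $Y\subseteq V$ is \emph{sound} if
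\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} every element of $\Gamma$ is the residue of a subset of $Y$ of size less than $q$;
\item\label{S2} either $Y$ is not balanced or $H[Y]$ has a perfect matching.
\end{enumerate}

\begin{lemma}\label{lem:sound}
There are constants $c>0$ and $j_0$ such that, if $X$ is $\rho$-typical and $j_0\le j\le|X|$, then a uniformly random $j$-subset $Y$ of $X$ is sound with probability at least $1-\ee^{-cj}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:sample}(b), with the required probability we have $d_Y(\cA)\ge d_V(\cA)-2\rho$ for every test family whose root lies in $Y$. We show that such a set $Y$ is sound. Each frequent label occurs at least $q$ times in $Y$, so \ref{S1} follows from \ref{L3} and Fact~\ref{fact:zero}.

Suppose that $Y$ is balanced. Choose $r=\lfloor j^{1/3}\rfloor$ independent uniformly random $a$-subsets of $Y$. With probability tending to $1$ as $j\to\infty$, they are pairwise disjoint and, by Chernoff's bound, include at least $\alpha r/4$ absorbers for every nonempty balanced $B\subseteq Y$ with $|B|\le q$. Fix such a choice, and call the chosen sets that span perfect matchings \emph{blocks}. We have $\delta_\ell(H[Y])\ge(\cs+\gamma/3)\binom{j-\ell}{k-\ell}$, and the blocks cover $O(j^{1/3})$ vertices. By Theorem~\ref{thm:almost}, the rest of $Y$ has a matching that misses a set $B_0$ of at most $2k$ vertices. Call its edges blocks too.

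By Fact~\ref{fact:zero}, some collection of fewer than $q$ blocks has the same total residue as all the blocks together. Remove these blocks and add their vertices to $B_0$. Since $Y$ is balanced, we obtain a balanced set of size at most $2k+qa$. By Fact~\ref{fact:zero} again, it splits into balanced sets of size at most $q$. Assign distinct absorbers to these sets from among the remaining blocks. This gives a perfect matching of $H[Y]$.
\end{proof}

The next lemma uses random clusters, following Kelly, M\"uyesser and Pokrovskiy \cite{KMP}, and corrects each residue with vertices of the next cluster, following Han and Zhao \cite{HZ}. We can afford clusters of unbounded size, so no redistribution step is needed.

\begin{lemma}\label{lem:cluster}
Let $c$ be as in Lemma~\ref{lem:sound}, let $X$ be $\rho$-typical, and let $m\le|X|$ be a sufficiently large integer. There is a random matching $M$ in $H[X]$ with the following properties.
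\begin{enumerate}[label=\textup{(R\arabic*)}]
\item\label{R1} $M$ is always a union of perfect matchings of disjoint balanced sets, called \emph{clusters}, each of size at most $3m$.
\item\label{R2} $M$ always covers all but at most $12|X|\ee^{-cm/2}+3m$ vertices of $X$. If $X$ is balanced, the term $3m$ can be omitted.
\item\label{R3} $M$ is $2\ee^k(8m/|X|)^{k-1}$-spread.
\end{enumerate}
\end{lemma}

\begin{proof}
Split $[|X|]$ into consecutive intervals $I_1,\dots,I_r$ with lengths between $m$ and $2m$, and put $I_{r+1}=\emptyset$. Order $X$ uniformly at random, and let $X_i$ be the set occupying $I_i$. Call $i\in[r]$ \emph{bad} if some set of positions $I\subseteq I_i\cup I_{i+1}$ with $|I\triangle I_i|\le2q$ is occupied by a set that is not sound. By Lemma~\ref{lem:sound}, this has probability at most $(4m+1)^{2q}\ee^{-c(m-2q)}\le\ee^{-cm/2}$. We condition on there being at most $2r\ee^{-cm/2}$ bad indices, an event of probability at least $1/2$.

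If $2\le i\le r$ and $i$ is not bad, use \ref{S1} to choose $J_i\subseteq X_i$ with $|J_i|<q$ such that $X_1\cup\dots\cup X_{i-1}\cup J_i$ is balanced. For all other $i\in[r+1]$ put $J_i=\emptyset$. The sets $Y_i=(X_i\setminus J_i)\cup J_{i+1}$ partition $X$ and have size at most $3m$. Discard $Y_i$ if $i$ or $i+1$ is bad, and discard $Y_r$ if $X$ is not balanced. Every remaining $Y_i$ is balanced and sound, so it spans a perfect matching. The union $M$ of these matchings satisfies \ref{R1} and \ref{R2}.

Let $S$ be a matching with $s\ge1$ edges. If $S\subseteq M$, then any two vertices in the same edge of $S$ have positions less than $4m$ apart. There are at most $(|X|(8m)^{k-1})^s$ such placements of $V(S)$. Before the conditioning, each has probability $(|X|-ks)!/|X|!\le(\ee/|X|)^{ks}$. The conditioning costs a factor of at most $2$, and \ref{R3} follows.
\end{proof}

\section{Making a dense family spread}\label{sec:repair}

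We now come to the central step. For a family $\cF$ and a set $R$, write $\cF(R)=\{U\setminus R:R\subseteq U\in\cF\}$.

\begin{lemma}\label{lem:repair}
Let $1/n\ll\theta\ll\varepsilon,1/\kappa,1/k$. Let $X\subseteq V$ with $|V|=n$ and $|X|\ge(1-\theta)n$, and let $\sqrt n\le u\le|X|$. Suppose that $\cF\subseteq\binom Xu$ satisfies
\[
|\cF|\ge\ee^{-\theta u}\binom{|X|}u.
\]
For each $v\in X$, let $E_v$ be a family of at least $\varepsilon n^{k-1}$ sets in $\binom Vk$ containing $v$, and give $v$ a list of $\lceil\varepsilon\log n\rceil$ uniformly random members of $E_v$, all choices being independent. With probability at least $1-n^{-\kappa}$, there is a matching $F$ of at most $2\theta u$ listed sets such that $\cF(V(F))$ is nonempty and a uniformly random member of it is $(4u/|X|)$-spread.
\end{lemma}

\begin{proof}
Choose $\eta$ with $\theta\ll\eta\ll\varepsilon,1/\kappa,1/k$. Put $\lambda=u/|X|$, and for $R\subseteq X$ define
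\[
w(R)=\lambda^{-|R|}\,\frac{|\cF(R)|}{|\cF|}.
\]
Thus $w(\emptyset)=1$. If $\cF(R)\ne\emptyset$ and $U'$ is uniform in $\cF(R)$, then
\begin{equation}\label{eq:marginal}
\PP[T\subseteq U']=\lambda^{|T|}\,\frac{w(R\cup T)}{w(R)}\qquad\text{for all }T\subseteq X\setminus R.
\end{equation}
For $|R|\le u$ we have $\binom{|X|-|R|}{u-|R|}\le\lambda^{|R|}\binom{|X|}u$, and so
\begin{equation}\label{eq:density}
|\cF(R)|\ge w(R)\,\ee^{-\theta u}\binom{|X|-|R|}{u-|R|}.
\end{equation}
In particular, $w(R)\le\ee^{\theta u}$ for every $R$.

\begin{claim}\label{claim:few}
If $w(R)\ge1$ and $|R|\le2k\theta u$, then at most $\eta n^{k-1}$ sets $T\in\binom{X\setminus R}{k-1}$ satisfy $w(R\cup T)<w(R)/2$.
\end{claim}

\begin{proof}
Let $\cB$ be the family of these sets. Put $X'=X\setminus R$, $u'=u-|R|$ and $\zeta=d_{X'}(\cB)$. If the claim fails, then $\zeta>\eta$. For $U'$ uniform in $\cF(R)$, equation \eqref{eq:marginal} gives
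\[
\EE d_{U'}(\cB)\le\frac\zeta2\,\lambda^{k-1}\binom{|X'|}{k-1}\Big/\binom{u'}{k-1}\le\frac{3\zeta}5.
\]
By Markov's inequality, at least a quarter of the sets $U'\in\cF(R)$ have $d_{U'}(\cB)\le4\zeta/5<\zeta-\eta/5$. By \eqref{eq:density}, these make up at least an $\ee^{-\theta u}/4$ fraction of all $u'$-subsets of $X'$. Since $u'\ge u/2$ and $\theta\ll\eta$, this contradicts Lemma~\ref{lem:sample}(a).
\end{proof}

We maintain a matching $F$ and a set $S$ of waiting vertices, disjoint from $V(F)$. Both are initially empty, and we always write $R=V(F)\cup S$. Repeat the following, making all choices by a fixed rule.
\begin{enumerate}[label=(\arabic*)]
\item If $S=\emptyset$, look for a nonempty $S'\subseteq X\setminus R$ with $w(R\cup S')>4^{|S'|}w(R)$. If there is one, set $S=S'$. Otherwise \emph{stop}.
\item If $S\ne\emptyset$, take $v\in S$ and read its list. Look for a listed set $T\cup\{v\}$ with $T\subseteq X\setminus R$ and $w(R\cup T)\ge w(R)/2$. If there is one, add it to $F$ and remove $v$ from $S$. Otherwise \emph{abort}.
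\end{enumerate}
Both operations preserve the inequality
\[
w(R)\ge2^{|F|}4^{|S|}.
\]
As $w(R)\le\ee^{\theta u}$, we always have $|F|+|S|\le2\theta u$. Hence the procedure terminates, and Claim~\ref{claim:few} applies at every stage.

A vertex whose list has been read lies in $V(F)$ from then on. So when (2) is applied to $v$, its list is independent of everything seen so far. By the claim, the number of unsuitable members of $E_v$ is at most
\[
\eta n^{k-1}+(|V\setminus X|+|R|)\,n^{k-2}\le2\eta n^{k-1}.
\]
The probability that we ever abort is thus at most $n(2\eta/\varepsilon)^{\varepsilon\log n}\le n^{-\kappa}$. If we stop, then $R=V(F)$ and $w(R)\ge1$, and the stopping rule together with \eqref{eq:marginal} says that a uniform member of $\cF(R)$ is $4\lambda$-spread.
\end{proof}

\section{Proof of Theorem~\ref{thm:tech}}\label{sec:tech}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
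Let $\rho$ and $c$ be as in Section~\ref{sec:cluster}. We may assume that $H_p\supseteq W_1\cup W_2$, where $W_1$ and $W_2$ are independent copies of $H_{p/2}$. We expose $W_1$, then the lists, and then $W_2$. Set
\[
u_0=\Big\lfloor\frac n{\log^{3k}n}\Big\rfloor,\qquad h=\frac{u_0}{\log^3n},\qquad h'=\Big\lfloor\frac{u_0}{\log^2n}\Big\rfloor,\qquad m=\lceil(\log\log n)^2\rceil.
\]

\medskip
\textbf{Step 1: Find a dense family of leftover sets.}
Fix $U_0\in\binom X{u_0}$. The set $X\setminus U_0$ misses only $o(n)$ vertices of $H$, so it is $\rho$-typical. Lemma~\ref{lem:cluster} gives a $\sigma$-spread random matching on it, with $\sigma=O((m/n)^{k-1})$. We have
\[
400\sigma\big(1+\log_2(n/h)\big)=O\big((\log\log n)^{2k-1}/n^{k-1}\big)\le p/2.
\]
Call $U_0$ \emph{successful} if some matching in the support has fewer than $h$ edges outside $W_1$. By Lemma~\ref{lem:fragment}, this has probability at least $1-2\cdot10^{-h}$.

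For successful $U_0$, take such a matching and discard every cluster in which it uses an edge outside $W_1$. Let $U$ be the set of vertices of $X$ outside the remaining clusters. Then $W_1[X\setminus U]$ has a perfect matching, and $U$ is balanced because $X$ and the clusters are. Moreover, $U\supseteq U_0$ and
\[
|U\setminus U_0|\le3m(h+1)+12n\ee^{-cm/2}\le h'.
\]

By Markov's inequality, with probability at least $1-8\cdot10^{-h}$ at least three quarters of the sets $U_0$ are successful. Fix such an outcome of $W_1$. The set $X$ is $(\rho/4)$-typical and there are $n^{O(1)}$ test families, so by Lemma~\ref{lem:sample}(a) at least three quarters of the sets $U_0$ are $(\rho/2)$-typical. Consider the sets $U$ obtained from those $U_0$ that have both properties. They have at most $h'+1$ different sizes, and each arises from at most $n^{h'}$ sets $U_0$. Hence, for some $u\in[u_0,u_0+h']$, those of size $u$ form a family $\cF$ with
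\[
|\cF|\ge\frac1{2(h'+1)n^{h'}}\binom{|X|}{u_0}\ge n^{-3h'}\binom{|X|}u\ge\ee^{-3u/\log n}\binom{|X|}u.
\]

\medskip
\textbf{Step 2: Make the family spread.}
Apply Lemma~\ref{lem:repair} with $\kappa+1$ in place of $\kappa$ and with a constant $\theta\ll\varepsilon,\rho,1/a,1/\kappa,1/k$. With probability at least $1-n^{-\kappa-1}$ we obtain a matching $F$ as described there, which we now fix. Its edges are balanced, so every $U'\in\cF(V(F))$ is balanced. Each such $U'$ has size at least $u/2$, and differs from a $(\rho/2)$-typical set in at most $h'+2k\theta u$ vertices. Thus it is $\rho$-typical.

\medskip
\textbf{Step 3: Cover one leftover set.}
Choose $U'\in\cF(V(F))$ uniformly. Given $U'$, let $M$ be the random matching on $U'$ from Lemma~\ref{lem:cluster}, with $m'=\lceil\log^2n\rceil$ in place of $m$. Since $U'$ is balanced and $12n\ee^{-cm'/2}<1$, the matching $M$ covers all of $U'$. If $S$ is a matching with $s$ edges, then $S\subseteq M$ requires $V(S)\subseteq U'$, and so
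\[
\PP[S\subseteq M]\le\Big(\frac{4u}{|X|}\Big)^{ks}\Big(2\ee^k\Big(\frac{16m'}u\Big)^{k-1}\Big)^s.
\]
Hence $M$ is $\sigma'$-spread with
\[
\sigma'=O\big(u\log^{2k-2}n/n^k\big)=O\big(n^{1-k}\log^{-k-2}n\big).
\]
Let $p'=400\sigma'(1+\log_2n)$. By Lemma~\ref{lem:fragment} with $h=1$, the $k$-graph $H_{p'}$ contains a perfect matching of some member of $\cF(V(F))$ with probability at least $4/5$. Since $m'p'\le p/2$, we can couple $m'$ independent copies of $H_{p'}$ inside $W_2$. So $W_2$ contains a perfect matching of some $U'\in\cF(V(F))$ with probability at least $1-5^{-m'}$.

Now $U=U'\cup V(F)$ lies in $\cF$. The matching of $U'$, the matching $F$ and a perfect matching of $W_1[X\setminus U]$ together form a perfect matching of $G[X]$. The total failure probability is at most $8\cdot10^{-h}+n^{-\kappa-1}+5^{-m'}\le n^{-\kappa}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:hit}}\label{sec:hit}

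We may assume that $n$ is large. Let $\phi:V\to\Gamma$ be an $(\alpha,a)$-good labelling of $H$, given by Lemma~\ref{lem:label}, with $\alpha<1/3$. Put $\varepsilon=\alpha/(16k)$ and $b=\lceil4/\varepsilon\rceil$.

\subsection{The process and its typical properties}

Give every edge $e\in H$ an independent Poisson process of \emph{arrivals} with rate $1$. Independently, each arrival of $e$ is \emph{free} with probability $1/2$, and otherwise is \emph{owned} by a uniformly random vertex of $e$. Thus the arrivals of the different kinds form independent Poisson processes. Let $G_t$ consist of the edges that have arrived by time $t$. Under the substitution $p=1-\ee^{-t}$, the process $(G_t)_{0\le t\le\infty}$ is the process $(H_p)$. Define $t_0$ and $t_1$ by
\[
\sum_{v\in V}\ee^{-t_0\deg_H(v)}=\log n,\qquad t_1=\frac{32k\log n}{\alpha n^{k-1}}.
\]
As all degrees lie between $\alpha n^{k-1}$ and $n^{k-1}$, we have
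\[
\frac{\log n}{2n^{k-1}}\le t_0\le\frac{\log n}{\alpha n^{k-1}}\le t_1.
\]
Each edge has a free arrival by time $t_0$ with probability $1-\ee^{-t_0/2}\ge\varepsilon\log n/n^{k-1}$.

Call a vertex \emph{poor} if by time $t_0$ it owns fewer than $2\varepsilon\log n$ arrivals of balanced edges, and let $P$ be the set of poor vertices. By \ref{L2}, the number of these arrivals is Poisson with mean at least $4\varepsilon\log n$. So Chernoff's bound gives
\begin{equation}\label{eq:poor}
\PP[v\in P]\le n^{-\varepsilon/2},
\end{equation}
and these events are independent for distinct $v$. Call a vertex \emph{thin} if it lies in fewer than $2kb$ arrivals of any kind by time $t_0$. Every thin vertex is poor.

Call $g\in\Gamma$ \emph{common} if at least $n^{k-1}\log n$ edges of $H$ have residue $g$. An edge whose residue is not common is \emph{rare}. Let $\Gamma_0$ be the subgroup generated by the common residues. For each common $g$, fix a set $D_g$ of exactly $\lceil n^{k-1}\log n\rceil$ edges with residue $g$. Let $E^*$ be the union of the sets $D_g$ and the set of rare edges, so that $|E^*|=O(n^{k-1}\log n)$. We measure distances in $G_{t_1}$, where two vertices are adjacent if they share an edge.

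\begin{lemma}\label{lem:process}
A.a.s.\ all of the following hold.
\begin{enumerate}[label=\textup{(E\arabic*)}]
\item\label{E1} $G_{t_0}$ has an isolated vertex, $|P|\le n^{1-\varepsilon/4}$, and by time $t_1$ every vertex owns at least $2\varepsilon\log n$ arrivals of balanced edges.
\item\label{E2} By time $t_1$, every pair of vertices lies in at most two arrivals.
\item\label{E3} Fewer than $b$ poor vertices lie within distance $2$ of any one vertex.
\item\label{E4} No two thin vertices are within distance $2$ of each other.
\item\label{E5} No edge of $E^*\cap G_{t_1}$ contains a vertex at distance at most $1$ from $P$.
\item\label{E6} For every $g\in\Gamma_0$ and every set $B_0$ of at most $kq$ vertices, $E^*\cap G_{t_0}$ contains a matching that has residue $g$, has fewer than $q$ edges and avoids $B_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A pair of vertices lies in at most $n^{k-2}$ edges, so the number of arrivals containing it by time $t_1$ is Poisson with mean $O(\log n/n)$. A union bound gives \ref{E2}. It also follows that the probability that two given vertices are isolated in $G_{t_0}$ is $1+o(1)$ times the product of the individual probabilities. The expected number of isolated vertices is $\log n$, so Chebyshev's inequality gives the first part of \ref{E1}. The second part follows from \eqref{eq:poor} and Markov's inequality. The third follows from Chernoff's bound, as the relevant means are at least $16\log n$.

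The presence of given edges is an increasing event in the arrivals, while given vertices being poor, or thin, is a decreasing event. By Harris's inequality, the probability that both occur is at most the product of their probabilities. We use this for the next three properties.

If \ref{E3} fails, then some connected set of $j\le2b$ edges of $G_{t_1}$ contains $b$ poor vertices. There are $O(n^{1+(k-1)j})$ connected sets of $j$ edges in $H$. So the probability is at most
\[
\sum_{j\le2b}O\big(n^{1+(k-1)j}\,t_1^j\,n^{-b\varepsilon/2}\big)=o(1).
\]

Two given vertices $v,w$ are within distance $2$ with probability $O(n^{k-2}t_1+n^{2k-3}t_1^2)=O(\log^2n/n)$. If both are thin, then fewer than $4kb$ arrivals meet $\{v,w\}$ by time $t_0$. The number of these arrivals is Poisson with mean $t_0\deg_H(v)+t_0\deg_H(w)-o(1)=O(\log n)$. Hence \ref{E4} fails with probability at most
\[
\frac{(\log n)^{O(1)}}n\sum_{v,w}\ee^{-t_0\deg_H(v)-t_0\deg_H(w)}=o(1).
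\]

If \ref{E5} fails, then an edge of $E^*\cap G_{t_1}$ either contains a poor vertex or meets another edge of $G_{t_1}$ that does. This has probability $O\big(|E^*|t_1(1+n^{k-1}t_1)n^{-\varepsilon/2}\big)=o(1)$.

Finally, let $g$ be common. The arrivals in $D_g$ are independent uniform members of $D_g$, and their number by time $t_0$ is Poisson with mean $\Omega(\log^2n)$. Two of them intersect with probability at most $kn^{k-1}/|D_g|=o(1)$. So a.a.s.\ the first $2kq$ of them form a matching in $G_{t_0}$. Every element of $\Gamma_0$ is a sum of fewer than $q$ common residues, and we can pick corresponding edges greedily from these matchings, since there are always fewer than $2kq$ vertices to avoid. This proves \ref{E6}.
\end{proof}

\subsection{From a solution to a perfect matching}

\begin{proof}[Proof of Theorem~\ref{thm:hit}]
The two conditions are clearly necessary. We show that a.a.s.\ they are sufficient at all times. By \ref{E1} there is nothing to prove for $t\le t_0$. We shall use Theorem~\ref{thm:tech} with $\kappa=2kq+1$.

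\medskip
\textbf{Step 1: Times $t\ge t_1$.}
Condition on the number of arrivals of balanced edges that each vertex owns by time $t_1$. By \ref{E1}, we may assume that all these numbers are at least $2\varepsilon\log n$. The arrivals counted for $v$ are then independent uniform balanced edges at $v$, and the free arrivals are unaffected. By Theorem~\ref{thm:tech} and a union bound, a.a.s.\ $G_{t_1}-B$ has a perfect matching for every set $B$ with $|B|\le kq$ and $\phi(B)=\phi(V)$. If $t\ge t_1$ and $G_t$ has a solution, then it has one with fewer than $q$ edges, and this solution extends to a perfect matching.

\medskip
\textbf{Step 2: Cover the poor vertices.}
We return to the unconditioned process. Reveal the number of arrivals of balanced edges that each vertex owns by time $t_0$. This determines $P$. Then reveal all arrivals of edges meeting $P$ up to time $t_1$, with their times and owners. From this information we construct a matching $M_P$ covering $P$, each of whose edges meets $P$. The construction succeeds whenever \ref{E1}--\ref{E4} hold.

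For each thin vertex take the first edge to arrive that contains it. These edges exist by \ref{E1} and are disjoint by \ref{E4}. Then treat the other poor vertices $v$ in a fixed order. If $v$ is not yet covered, take the earliest edge of $G_{t_0}$ that contains $v$ and avoids all edges chosen so far. To see that there is one, note that by \ref{E3} fewer than $b$ chosen edges meet an edge of $G_{t_0}$ at $v$. By \ref{E2}, they block fewer than $2kb$ arrivals at $v$, and $v$ is not thin. By construction,
\begin{equation}\label{eq:MP}
M_P\subseteq G_t\quad\text{whenever }t\ge t_0\text{ and }G_t\text{ has no isolated vertex.}
\end{equation}

For $v\notin P$, let $E_v$ be the set of balanced edges that contain $v$ and avoid $P$. Under \ref{E1} we have $|E_v|\ge\varepsilon n^{k-1}$ and $|V(M_P)|\le kn^{1-\varepsilon/4}$. Under \ref{E2} and \ref{E3}, the vertex $v$ owns at least $2\varepsilon\log n-2b\ge\lceil\varepsilon\log n\rceil$ arrivals in $E_v$ by time $t_0$. These conclusions, and the success of the construction, are determined by the revealed information. So we may fix an outcome of that information for which they hold, without further conditioning.

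The arrivals in $E_v$ owned by $v$ by time $t_0$ are now independent uniform members of $E_v$, independently for all $v\notin P$. The free arrivals of edges avoiding $P$ are unaffected. Theorem~\ref{thm:tech} and a union bound show that a.a.s.
\begin{equation}\label{eq:all}
\begin{gathered}
G_{t_0}-(V(M_P)\cup B)\text{ has a perfect matching for every set }B\\
\text{such that }|B|\le2kq\text{ and }V\setminus(V(M_P)\cup B)\text{ is balanced.}
\end{gathered}
\end{equation}

\medskip
\textbf{Step 3: Times $t_0\le t\le t_1$.}
Assume \ref{E1}--\ref{E6} and \eqref{eq:all}. Suppose that $G_t$ has no isolated vertex and contains a solution $M$, which we may take to have fewer than $q$ edges. By \eqref{eq:MP}, we have $M_P\subseteq G_t$. Let $M_1$ be the set of rare edges of $M$. By \ref{E5}, every edge of $E^*\cap G_{t_1}$ is disjoint from $V(M_P)$. In particular, $M_1$ avoids $V(M_P)$, and $M_P$ has no rare edge. Therefore
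\[
g:=\phi(V)-\phi(M_1)-\phi(M_P)=\phi(M\setminus M_1)-\phi(M_P)\in\Gamma_0.
\]
By \ref{E6}, there is a matching $M_2\subseteq E^*\cap G_{t_0}$ with residue $g$ and fewer than $q$ edges that avoids $V(M_1)$. It also avoids $V(M_P)$. Now \eqref{eq:all}, with $B=V(M_1\cup M_2)$, extends $M_P\cup M_1\cup M_2$ to a perfect matching of $G_t$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:alg}

An \emph{integral weighting} of a $k$-graph $G$ is a map $x:E(G)\to\ZZ$ with $\sum_{e\ni v}x(e)=1$ for every vertex $v$. Negative weights are allowed. Its existence is a question about a linear system over $\ZZ$, which can be decided in polynomial time \cite{KB}. Define
\[
b_0=0,\qquad b_{i+1}=k^2qb_i+kq,\qquad K=kqb_q.
\]

\begin{procedure}\label{proc}
Given a $k$-graph $G$, go through all sets $S\subseteq V(G)$ with $|S|\le K$. For each of them, search for a matching $M$ in $G$ with at most $|S|$ edges such that $M$ covers $S$ and $G-V(M)$ has an integral weighting. Accept if every search succeeds, and reject otherwise.
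\end{procedure}

The set $S$ plays the role of the bounded exceptional set in the certificates of Keevash, Knox and Mycroft \cite{KKM}. The next lemma needs no assumption on the degrees of $G$.

\begin{lemma}\label{lem:accept}
If Procedure~\ref{proc} accepts $G$, then $G$ has no isolated vertex, and $G$ contains a solution for every labelling $\phi:V(G)\to\Gamma$ with $|\Gamma|\le q$.
\end{lemma}

\begin{proof}
Taking $S=\emptyset$ shows that $G$ has an integral weighting, so no vertex is isolated.

For $g\in\Gamma$, let $M_g$ be a largest matching formed by edges of $G$ with residue $g$. One of the $q+1$ disjoint intervals $(b_i,b_{i+1}]$ with $0\le i\le q$ contains none of the numbers $|M_g|$. Fix such an $i$. Call $g$ \emph{small} if $|M_g|\le b_i$ and \emph{large} if $|M_g|>b_{i+1}$. Let $S$ be the union of the sets $V(M_g)$ over all small $g$. Then $|S|\le kqb_i\le K$, and $S$ meets every edge whose residue is small.

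Let $M$ be the matching found for $S$, and let $x$ be an integral weighting of $G-V(M)$. Then
\[
\phi(V(G))-\phi(M)=\sum_{e\in G-V(M)}x(e)\,\phi(e),
\]
and all the residues $\phi(e)$ on the right are large. By Fact~\ref{fact:zero}, this sum equals $g_1+\dots+g_r$ for some large $g_1,\dots,g_r$ with $r<q$. Extend $M$ greedily by one edge from each of $M_{g_1},\dots,M_{g_r}$. This is possible because at most $k|S|+kq\le b_{i+1}$ vertices must be avoided at any step. The result is a solution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use Procedure~\ref{proc}. It solves $O(n^{(k+1)K})$ integer linear systems, each with at most $n$ equations, at most $n^k$ unknowns and coefficients in $\{0,1\}$. Since $K$ depends only on $k$, the running time is $O(n^c)$ for some $c=c(k)$.

Suppose that $G$ has a perfect matching. For any $S$, its edges meeting $S$ can serve as $M$, and its other edges give an integral weighting of $G-V(M)$. So $G$ is accepted.

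Conversely, let $H$ be $(\ell,\gamma)$-dense, let $\phi$ be the labelling from Theorem~\ref{thm:hit}, and suppose that the event described there holds. If $H_p$ is accepted, then by Lemma~\ref{lem:accept} it has no isolated vertex and contains a solution for $\phi$. Hence it has a perfect matching.
\end{proof}

\section{Dirac hypergraphs}\label{sec:dirac}

\begin{proof}[Proof of Corollary~\ref{cor:dirac}]
In case (a), $H$ is $(\ell,\gamma)$-dense. In case (b) it is $(k-1,1/10)$-dense for large $n$, because $c^*_{k,k-1}=1/k$ (see \cite{AFHRRS}). So we can use the notation of Section~\ref{sec:hit}. By Theorem~\ref{thm:hit} and \ref{E1}, the hitting time statement follows once we show that $G_{t_0}$ a.a.s.\ contains a solution. If $\phi(V)\in\Gamma_0$, this is given by \ref{E6}.

\medskip
\textbf{Case (a).}
Let $j$ be a large constant. There are $o(n^k)$ rare edges. So by Lemmas~\ref{lem:sample} and~\ref{lem:sound}, some sound $j$-set $Y$ spans no rare edge and has $\delta_\ell(H[Y])\ge(\max\{1/2,\cs\}+\gamma/2)\binom{j-\ell}{k-\ell}$. By \ref{S1}, we can delete fewer than $q$ vertices from $Y$ to get a set $Y'$ with $\phi(Y')=\phi(V)$. By \ref{L1}, $k$ divides $|Y'|$. Hence $H[Y']$ has a perfect matching \cite{AFHRRS}. None of its edges is rare, so $\phi(V)\in\Gamma_0$.

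\medskip
\textbf{Case (b).}
Let $\bar\phi$ be the induced labelling with values in $\bar\Gamma=\Gamma/\Gamma_0$. We may assume that $\bar\phi(V)\ne0$. Every edge $e$ with $\bar\phi(e)\ne0$ is rare, and the homomorphism $\pi$ descends to $\bar\Gamma$. Let $D$ be the set of values that $\bar\phi$ takes at least $\alpha n$ times. By \ref{L3}, $D$ generates $\bar\Gamma$.

Take any $x_1,\dots,x_{k-1}\in D$. There are $\Omega(n^{k-1})$ sets of $k-1$ vertices with these labels, so one of them lies in only $O(\log n)$ rare edges. Hence at least $n/2-O(\log n)$ vertices have label $-(x_1+\dots+x_{k-1})$. It follows that these sums take at most two values, and that their negatives lie in $D$. In particular $D=\{x,x+g\}$ for some $x$ and $g$, where possibly $g=0$. Since $k\ge3$, the sums include $(k-1)x+ig$ for $i=0,1,2$, which forces $2g=0$. Also $-(k-1)x\in D$, so $kx\in\{0,g\}$.

Every element of $\bar\Gamma$ has the form $ix$ or $ix+g$, and its image under $\pi$ is $i$ modulo $k$. So the kernel of $\pi$ in $\bar\Gamma$ is $\{0,g\}$. Consequently $\bar\phi(V)=g\ne0$, every vertex has its label in $D$, and every $k$-set has residue $0$ or $g$.

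The $k$-graph $H^0$ of all $k$-sets $e$ with $\bar\phi(e)=0$ has no perfect matching. So some $(k-1)$-set has degree less than $m_{k-1}(k,n)$ in $H^0$. The same holds for all of the $\Omega(n^{k-1})$ sets with the same labels, and each of them lies in an edge of $H\setminus H^0$. Thus $H$ has $\Omega(n^{k-1})$ edges $e$ with $\bar\phi(e)=g$, and a.a.s.\ one of them arrives by time $t_0$. For this edge $\phi(V)-\phi(e)\in\Gamma_0$, so \ref{E6} extends it to a solution in $G_{t_0}$.

\medskip
\textbf{The limiting probability.}
Put $\lambda=\sum_v(1-p)^{\deg_H(v)}$. It remains to show that $H_p$ has no isolated vertex with probability $\ee^{-\lambda}+o(1)$. By passing to subsequences and using monotonicity in $p$, we may assume that $\lambda$ has a finite positive limit. Then $p=\Theta(\log n/n^{k-1})$, and each term of $\lambda$ is $o(1)$. Since a pair lies in at most $n^{k-2}$ edges, any fixed number of vertices are all isolated with probability $1+o(1)$ times the product of the individual probabilities. So the $r$th factorial moment of the number of isolated vertices is $\lambda^r+o(1)$ for each fixed $r$, and this number is asymptotically Poisson.
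\end{proof}

\section{Concluding remarks}

The margin $\gamma>0$ is needed in Theorem~\ref{thm:hit}. Let $H$ consist of all triples meeting a fixed set $Z$ of $n/3$ vertices, so that $\delta_2(H)=n/3$. A vertex outside $Z$ lies in $(5/18+o(1))n^2$ edges. Only the $(2/9+o(1))n^2$ of them that meet $Z$ exactly once can appear in a perfect matching. So for $p=4\log n/n^2$, a.a.s.\ $H_p$ has neither an isolated vertex nor a perfect matching. On the other hand, a uniformly random perfect matching of $H$ is $O(n^{-2})$-spread, and for any given labelling with $|\Gamma|\le q$ it contains a solution with fewer than $q$ edges. By repeated use of Lemma~\ref{lem:fragment}, $H_p$ a.a.s.\ contains a solution. The decision problem for $H$ itself remains tractable at codegree exactly $n/k$ \cite{Han}, and we ask whether Theorem~\ref{thm:main} extends to that case.

Procedure~\ref{proc} decides whether a perfect matching exists but does not find one. Our proof handles exponentially large families of leftover sets and gives no efficient search algorithm.

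We have not treated the $F$-factor problem of \cite{HZ}. Lemma~\ref{lem:repair} makes no use of the host, so it may also help with hitting times for factors and other spanning structures.

\end{document}
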